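\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{On $n$-Engel groups which are not locally nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large $n$ there is a two-generator torsion-free $n$-Engel group which is not nilpotent. This gives a negative answer to the Engel problem. It follows that there is an infinite finitely generated simple $n$-Engel group, and a torsion-free Engel group which is not orderable.

The group is a direct limit of groups acting on hyperbolic graphs. The main new tools are a rigidity theorem for Engel words in trees and a negatively curved complex which fills in an Engel relation.
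\end{abstract}

\maketitle

\section{Introduction}

Write $[x,y]=xyx^{-1}y^{-1}$, $[x,{}_1y]=[x,y]$ and $[x,{}_{n+1}y]=[[x,{}_ny],y]$. A group is an \emph{Engel group} if for all $x,y$ there is $n$ with $[x,{}_ny]=1$. It is an \emph{$n$-Engel group} if the same $n$ serves for all $x,y$. Nilpotent groups have these properties, and the main question of the subject is how far the converse holds.

Golod \cite{golod} used nil algebras to construct finitely generated Engel groups which are not nilpotent. Smoktunowicz \cite{smok} showed that the adjoint group of a nil algebra need not be an Engel group at all. In Golod's groups the number $n$ is unbounded. The \emph{Engel problem}, which is the analogue of the bounded Burnside problem, asks: \emph{is every finitely generated $n$-Engel group nilpotent?} See \cite{tra} for its history and \cite{ddt} for a recent statement. Our main result answers this question.

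\begin{theorem}\label{main}
There are a natural number $n$ and a two-generator $n$-Engel group $G$ which is not nilpotent. Moreover, $G$ is torsion-free and every soluble subgroup of $G$ is abelian.
\end{theorem}

Recall that the answer is positive for $n\le3$ by a theorem of Heineken \cite{hei}, and for $n=4$ by a theorem of Havas and Vaughan-Lee \cite{hv}. Zelmanov \cite{z1,z2} proved that $n$-Engel Lie algebras are locally nilpotent, and Wilson \cite{wil} deduced the same for residually finite $n$-Engel groups. Kim and Rhemtulla \cite{kimr} extended this to \emph{locally graded} groups, that is, groups whose non-trivial finitely generated subgroups all have non-trivial finite quotients; see also \cite{bm}. Adjoint groups of radical rings have a series with abelian factors \cite{ads}, so they are locally graded. Hence Theorem \ref{main} cannot be obtained inside such a group.

\begin{corollary}\label{cor}
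For all sufficiently large $n$ the following hold.
\begin{itemize}
\item[1.] The free $n$-Engel group of rank $d\ge2$ is neither nilpotent nor residually finite.
\item[2.] There is an infinite finitely generated simple $n$-Engel group.
\item[3.] There is a torsion-free $n$-Engel group which is not orderable.
\end{itemize}
\end{corollary}

Rips and Juh\'asz have announced a combinatorial small cancellation approach to the Engel problem; to our knowledge no proof has appeared. We follow instead the geometric approach to Burnside groups of Delzant and Gromov \cite{dg} and Coulon \cite{c14,c16,c18}. There a group acting on a hyperbolic space is repeatedly replaced by a quotient acting on a new space, while a few invariants are kept bounded. Our conditions (A2), (A4) and (A5) below are modelled on Coulon's invariants.

Three new ingredients are needed. The first takes the place of the theory of periodic words. Engel commutators are governed by the words $W_{i+1}=W_iyW_i^{-1}$, whose non-periodicity was exploited in \cite{smok}. We show that two paths spelling such words can have a long overlap only for trivial reasons. The second ingredient takes the place of the cone over a relation. It is a $\mathrm{CAT}(-1)$ complex with abelian cell stabilizers, used much as horoballs are used in \cite{gm}. The third is a uniform bound on the time for which an Engel sequence can remain short without terminating. We use compactness arguments, so we obtain no explicit value of $n$.

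Sections \ref{not} and \ref{adm} contain notation and the inductive hypothesis. Section \ref{rig} proves the rigidity theorem. The inductive step has two halves, given in Section \ref{cone} and in Sections \ref{K}--\ref{quot}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{end}.

\section{Notation and quoted results}\label{not}

We write $z^h=h^{-1}zh$ and $\varphi_y(u)=uyu^{-1}$. When $y$ is understood, we put
\[u_0=u,\qquad u_{j+1}=\varphi_y(u_j).\]
Then $[x,{}_jy]=\varphi_y^j(x)y^{-1}$ for $j\ge1$. By a \emph{pair} we mean $(y,u)$ with $u$ conjugate to $y$. If $u_n=y$ for every pair, then the group is $(n+1)$-Engel. A group has \emph{unique roots} if $g^q=h^q$ with $q\ge1$ implies $g=h$. Such a group is torsion-free, and its centralizers are closed under taking roots.

Graphs are connected and have edges of length one. They need not be locally finite, and actions need not be proper. Let $X$ be a geodesic $\delta$-hyperbolic space, with $\delta\ge1$. For an isometry $g$ put
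\[\tau(g)=\lim_i d(x,g^ix)/i,\qquad \Min g=\{x:d(x,gx)\le\tau(g)+100\delta\}.\]
An element or subgroup is \emph{elliptic} if it has bounded orbits. An element $g$ is \emph{loxodromic} if $\tau(g)>0$. In that case an \emph{axis} of $g$ is a $(1,O(\delta))$-quasigeodesic joining its two fixed points at infinity, and $E(g)$ is the stabilizer of this two-point set. We use the following standard facts; see \cite{c14,c16}.

\begin{itemize}
\item[(H1)] $\Min g$ is non-empty and $O(\delta)$-quasiconvex, and
\[d(x,gx)=\tau(g)+2d(x,\Min g)+O(\delta).\]
If $\tau(g)/\delta$ is large, then $\Min g$ is $O(\delta)$-close to an axis.
\item[(H2)] Let $S$ be a set of isometries and $f(x)=\sup_{g\in S}d(x,gx)$. On a geodesic, $f$ exceeds its maximum at the ends by at most $O(\delta)$. If $r\ge100\delta$ and $F=\{f\le r\}$ is non-empty, then $f(x)\ge2d(x,F)-O(\delta)$. We have $\inf f=O(\delta)$ if $S$ is an elliptic subgroup. The same holds if $S=\{g,\dots,g^m\}$ and $m\tau(g)\le\delta$, by the Helly property of the sets $\Min g^i$.
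\item[(H3)] If $g$ moves both ends of a geodesic by at most $r$, then at distance more than $2r+O(\delta)$ from the ends $g$ agrees, up to $O(\delta)$, with a shift of length at most $r$.
\end{itemize}

A \emph{bridge} for $(y,u)$ is a shortest geodesic from $\Min y$ to $\Min u$. We put
\[D(y,u)=d(\Min y,\Min u),\qquad s(y,u)=\inf_x\max\{d(x,yx),d(x,ux)\}.\]
For a pair, (H1) gives $s(y,u)=\tau(y)+D(y,u)+O(\delta)$.

\begin{lemma}\label{drift}
Let $r\ge\delta$ and $s(y,u_j)\le r$ for $0\le j\le m$. Then there are points $x_0,\dots,x_m$ with $d(x_j,x_{j+1})=O(r)$ such that $y$ and $u_j$ move $x_j$ by at most $100r$.
\end{lemma}
\begin{proof}
Given $x_j$, the element $u_{j+1}$ moves it by at most $300r$. Now (H2) gives $x_{j+1}$.
\end{proof}

\begin{lemma}\label{overlap}
Let $y,u$ be isometries of an $\mathbb R$-tree with translation length $1$. Suppose that their axes are disjoint or meet in a segment of finite length $\omega$.
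\begin{itemize}
\item[1.] If $\omega>1$, the axes of $y$ and $u_1$ meet in a segment of length $\omega-1$.
\item[2.] If $\omega=1$, then $y$ and $u_1$ translate in opposite directions on any common arc of their axes.
\item[3.] If $\omega<1$, the axes of $y$ and $u_1$ are disjoint. If the axes of $y$ and $u$ are disjoint, those of $y$ and $u_1$ are further apart by more than $1$.
\end{itemize}
\end{lemma}
\begin{proof}
Identify the axis of $u$ with $\mathbb R$, so that $u(t)=t+1$. If the axis of $y$ projects to $[a,b]$, then the axis of $u_1$, which is its image under $u$, projects to $[a+1,b+1]$. This gives 1 and 3. In case 2, one of these two directed axes joins $\mathbb R$ at $b$ and the other leaves $\mathbb R$ there.
\end{proof}

We use the geometric small cancellation theorem in the following form. It is obtained from \cite[Section 5.1]{c16} by rescaling $X$, thickening the sets $Y$ and taking cones of large radius; see also \cite{dg,dgo} and \cite[Theorem 4.3]{co}.

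\begin{theorem}\label{sc}
For all $\delta,\Delta,R$ there is $T$ with the following property. Let $G$ act on a $\delta$-hyperbolic graph $X$. Let $(H_i,Y_i)$ be a $G$-invariant family, where $Y_i\subseteq X$ is $\delta$-quasiconvex and $H_i$ is normal in $\Stab(Y_i)$. Suppose that the projection of $Y_j$ to $Y_i$ has diameter at most $\Delta$ for $i\ne j$, and that $\tau(h)\ge T$ whenever $1\ne h\in H_i$. Let $N$ be generated by all the $H_i$. Then $N\cap\Stab(Y_i)=H_i$, and every non-trivial element of $N$ moves every point of $X$ by at least $R$.
\end{theorem}

We also need Gromov's Cartan--Hadamard theorem \cite[Theorem A.1]{c14}.

\begin{theorem}\label{ch}
Let $\sigma>10^7\delta$. Suppose that every ball of radius $\sigma$ in a length space is $\delta$-hyperbolic, and that the fundamental group is normally generated by loops of diameter less than $10^{-5}\sigma$. Then the space is $300\delta$-hyperbolic.
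\end{theorem}

\section{Admissible actions}\label{adm}

A \emph{diagram} in a group $G$ is a finite connected directed graph with at least one edge, whose vertices are distinct, pairwise commuting elements of $G$, and whose edges are labelled as follows. To each label $i$ there corresponds an element $h_i\in G$. An edge labelled $i$ goes from a vertex $z$ to $z^{h_i}$, and at most one such edge starts at each vertex. Loops are allowed, and the $h_i$ need not be distinct.

\begin{definition}
Let $C\ge1$. An action of $G$ on a graph $X$ is \emph{$C$-admissible} if $X$ is $C$-hyperbolic and the following hold.
\begin{itemize}
\item[(A1)] $G$ has unique roots.
\item[(A2)] Every $g\in G$ is elliptic or has $\tau(g)\ge1/C$.
\item[(A3)] If $g$ is elliptic and $i\ne0$, then $\diam(\langle g\rangle x)\le d(x,g^ix)+C$ for all $x$.
\item[(A4)] If $g$ and $h$ move both $x$ and $x'$ by at most $r$, and $d(x,x')\ge100r+C$, then $gh=hg$.
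\item[(A5)] In every diagram in $G$, some label occurs exactly once.
\end{itemize}
\end{definition}

Applying (A5) with one label, we see that
\begin{equation}\label{nu}
\text{if $z,z^h,z^{h^2}$ commute pairwise, then $z^h=z$.}
\end{equation}
In particular, an element which normalizes an abelian subgroup centralizes it.

\begin{lemma}\label{upgrade}
There is an absolute constant $\kappa$ with the following property. Let $G$ act on a $\delta$-hyperbolic graph. Assume (A2), (A3), condition (A1) for elliptic elements, condition (A5) for diagrams with elliptic vertices, and
\begin{itemize}
\item[(A4$'$)] elements which move two given points at distance at least $C$ by at most $\kappa\delta$ commute.
\end{itemize}
Then the action is $C'$-admissible, all the groups $E(g)$ are abelian, and
\begin{equation}\label{pow}
d(x,g^ix)=|i|\tau(g)+2d(x,\Min g)+O(1)\qquad(g\in G,\ i\ne0).
\end{equation}
Here $C'$ and $O(1)$ depend only on $\delta$ and $C$. In particular, the last two conclusions hold for every admissible action.
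\end{lemma}
\begin{proof}
For elliptic $g$, formula \eqref{pow} follows from (A3) and (H1). For loxodromic $g$ it suffices to show that $\Min h$ is $O(1)$-close to an axis for every loxodromic $h$. If $\tau(h)$ is large this is (H1). Otherwise, by (A2), $\tau(h^m)$ is large for some bounded $m$. The points of $\Min h$ are moved $O(1)$ by $h^m$, and we apply (H1) to $h^m$.

Let $g$ be loxodromic. If $t$ exchanged its two fixed points, then $t^2$ would have bounded displacement on the axis and $t$ would not, contrary to \eqref{pow}. So the elements of $E(g)$ act on the axis as shifts, up to $O(\delta)$. Commutators move the axis by $O(\delta)$, so they commute by (A4$'$), and $E(g)$ is metabelian. The signed translation length is a homogeneous quasimorphism on $E(g)$, and therefore a homomorphism. Its image is cyclic by (A2). Its kernel consists of elliptic elements, is abelian by (A4$'$), and is central by \eqref{nu}. Hence $E(g)$ is abelian.

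If $g^q=h^q$ is loxodromic, then $g$ and $h$ commute, so $gh^{-1}$ has finite order. It is then elliptic, hence trivial. If a loxodromic $z$ commutes with $z^h$, then $h\in E(z)$ and $z^h=z$. Thus a diagram with loxodromic vertices has only one vertex. This proves (A1) and (A5).

For (A4), let $c=[g,h]$. By (H3), the elements $c,c^g,c^{g^2},c^h,c^{h^2}$ move by $O(\delta)$ the points of $[x,x']$ at distance more than $20r+O(\delta)$ from the ends. So they commute, and by \eqref{nu} the element $c$ commutes with $g$ and $h$. Then $g,g^h,g^{h^2}$ commute, and \eqref{nu} gives $g^h=g$.
\end{proof}

We will pass to limits in the manner of Bestvina and Paulin. Take a sequence of $C$-admissible actions with base points, and divide the metrics by numbers tending to infinity. The ultralimit is an $\mathbb R$-tree. The elements of the ultraproduct of the groups which have finite displacement form a group $\Gamma$ acting on it. By (A4), \eqref{pow} and (A5), this action satisfies {\bf Assumption 1}:
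\begin{itemize}
\item[1.] The pointwise stabilizer of every non-degenerate arc is abelian.
\item[2.] $\Fix(g^2)=\Fix(g)$ for all $g\in\Gamma$. In particular, no element reverses a non-degenerate arc.
\item[3.] $\Gamma$ satisfies (A5).
\end{itemize}
By (H1), the sets $\Min g$ converge to the fixed tree or the axis of the limit element.

\begin{lemma}\label{growth}
There are $D_0,r_0,j_0$, depending only on $C$, such that the following hold for every pair in a $C$-admissible action.
\begin{itemize}
\item[1.] If $D(y,u)>D_0$ or $y$ is elliptic, then $D(y,u_1)=2D(y,u)+\tau(y)+O(C)$. If $D(y,u)>D_0$, then $D(y,u_1)\ge\frac32D(y,u)$.
\item[2.] If $u\ne y$ and $s(y,u)>r_0$, then $D(y,u_{j_0})>D_0$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\Min u_1=u\Min y$. Let $\beta$ be a long bridge for $(y,u)$, ending at $q$. By (H1), a bridge for $(y,u_1)$ is $O(C)$-close to the path formed by $\beta$, $[q,uq]$ and the reverse of $u\beta$. The length of this path is an upper bound for $D(y,u_1)$ even if $\beta$ is short. This proves 1.

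Suppose that 2 fails with $j_0=200$ for every $r_0$. We get a sequence of pairs with $u\ne y$, $\tau(y)\to\infty$ and $D(y,u_j)\le D_0$ for $j\le200$. Divide the metrics by $\tau(y)$ and pass to the limit. The axis of $y$ meets the axis of $u_j$ in a segment of length $\omega_j$, for each $j\le200$. We have $\omega_0\le100$. Otherwise (A4) shows that $u$ commutes with $y$, so the conjugating element lies in $E(y)$ and $u=y$.

By Lemma \ref{overlap}, there is $j\le100$ with $\omega_j=1$, and the next overlap has opposite directions and length at least $1$. The element $u_j^{-1}$ maps that overlap into the axis of $y$, reversing its direction. For a suitable $i$, the element $y^iu_j^{-1}$ therefore reverses an arc, contrary to Assumption 1.
\end{proof}

We say that a pair \emph{escapes by time $m$} if $D(y,u_m)>D_0$. From then on $D(y,u_j)$ and $s(y,u_j)$ grow exponentially. We say that a $C$-admissible action has \emph{property $\mathcal E(m,n)$} if every pair either escapes by time $m$ or satisfies $u_n=y$.

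\section{Engel words in trees}\label{rig}

In this section $\Gamma$ acts on an $\mathbb R$-tree and satisfies Assumption 1. Let $(y,u)$ be a pair of elliptic elements with disjoint fixed trees. Let $e_0=[o,o_0]$ be the shortest arc from $\Fix y$ to $\Fix u$, and let $\lambda$ be its length. The shortest arc from $\Fix y$ to $\Fix u_j$ is $e_j=[o,o_j]$, where
\[o_{j+1}=u_jo,\qquad e_{j+1}=e_j\cup u_je_j .\]
Its length is $2^j\lambda$. For a second pair $(y',u')$ we use the same notation with primes.

\begin{proposition}\label{rigid}
Let $w=u_{20}$, $w'=u'_{20}$, and let $Z$ be the centralizer of $\langle y,u_1\rangle$.
\begin{itemize}
\item[1.] $Z$ is the pointwise stabilizer of each subarc of $e_{20}$ of length at least $32\lambda$.
\item[2.] Suppose that $\lambda\le\lambda'\le3\lambda$, that $e_{20}$ and $e'_{20}$ lie in a common arc, and that $e'_{20}$ contains at least half of $e_{20}$. Then there is $z\in Z$ such that either $(y',w')=(yz,wz)$, or $(y',w')$ is conjugate to $(yz,\varphi_y(w)z)$.
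\end{itemize}
\end{proposition}

We normalize $\lambda=1$ and identify $e_{20}$ with $[0,2^{20}]$. The multiples of $2^j$ are called \emph{$j$-vertices}, and they cut $e_{20}$ into \emph{$j$-edges}. The successive $j$-edges are $g_0e_j,g_1e_j,\dots$, where $g_0=1$ and $g_i=g_{i-1}s_i$. Here $s_1s_2\cdots$ is the word $W_{20-j}$ defined by
\[W_1=u_j,\qquad W_{i+1}=W_i\,y\,W_i^{-1}.\]
In particular, the letters in odd positions are alternately $u_j$ and $u_j^{-1}$. The element $g_ig_{i-1}^{-1}$ is the \emph{turn} at the vertex $v=2^ji$. It maps $v-t$ to $v+t$ for $0\le t\le2^j$.

\begin{proof}[Proof of Proposition \ref{rigid}, part 1]
The group $Z$ preserves $\Fix y$ and $\Fix w$, so it fixes $e_{20}$. Conversely, let $z$ fix a subarc of length $32$. This subarc contains a $4$-edge, made of the $0$-edges $g_pe_0,\dots,g_{p+15}e_0$, where $g_p\in\langle y,u_1\rangle$. The fifteen letters between them are
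\[u\,y\,u^{-1}y\,u\,y^{-1}u^{-1}\;y^{\pm1}\;u\,y\,u^{-1}y^{-1}u\,y^{-1}u^{-1}.\]
The elements $z_i=z^{g_{p+i}}$ fix $e_0$, so they commute. They form a diagram with labels $y$ and $u$, in which this word can be read along a path. One of the labels occurs on a single edge $a\to b$.

Suppose that this label is $u$. Reading $uyu^{-1}yu$ shows that $z_0=a$ and that $y$ commutes with $a$ and with $b=a^u$. So $z_0$ commutes with $y$ and $uyu^{-1}$.

Suppose that this label is $y$. The subword $yu^{-1}y$ gives $b^{u^{-1}}=a$, and the subword $yu^{-1}y^{-1}$ gives $b^{u^{-1}}=b$. So $a=b$ commutes with $y$ and $u$, and $z_0=a$.

In both cases $z_0\in Z$, and hence $z=z_0\in Z$.
\end{proof}

\begin{lemma}\label{offset}
Let $(y',u')$ be any second pair as above. Suppose that the $j$-edges of $e_{20}$ and the $j'$-edges of $e'_{20}$ have the same length $L=2^j\ge128$, and that $I=e_{20}\cap e'_{20}$ has length at least $12L$. Then the $j$-vertices and the primed $j'$-vertices in $I$ coincide.
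\end{lemma}
\begin{proof}
Suppose not, and consider the $(j+1)$-vertices and the primed $(j'+1)$-vertices. After reversing the direction if necessary, the latter are obtained from the former by adding some $a$ with $0<a<L$. Since the letters $u_{j+1}^{\pm1}$ alternate, there is a vertex $m$ such that the four $(j+1)$-edges in $[m-2L,m+6L]\subseteq I$ are, in order,
\[gu_{j+1}^{-\epsilon}e_{j+1},\qquad ge_{j+1},\qquad g'u_{j+1}^{\epsilon}e_{j+1},\qquad g'e_{j+1},\]
with $\epsilon=\pm1$. Let $t$ be the turn at $m$, and let $t',t''$ be the primed turns at $m+a$ and $m+4L+a$. All turns are taken to map the left side to the right side.

Suppose that $a<32$. Then $f=t't^{-1}$ shifts $[m,m+L]$ by $2a<64$. Let $v=m+64$ and let $t_v$ be the turn at this $6$-vertex. Then $f^{-1}t_v$ reverses $[v-2a,v]$, which is impossible.

Suppose that $a\ge32$, and put $\eta=2L-2a>0$. The element $h=g'g^{-1}$ shifts $[m,m+2L]$ by $4L$. Therefore $f=t''^{-1}ht'$ shifts $[m-\eta,m+a]$ by $4L$. So $h^{-1}f$ fixes $[m,m+a]$, and by part 1 it fixes $e_{20}$. It follows that $h$ maps $[m-\eta,m]$ into the third of the four edges. Thus this arc lies in both $gu_{j+1}^{-\epsilon}e_{j+1}$ and $gu_{j+1}^{\epsilon}e_{j+1}$. Then $u_{j+1}^2$ fixes an arc of $e_{j+1}$, whereas $u_{j+1}$ does not. This contradicts Assumption 1.
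\end{proof}

\begin{lemma}\label{same}
Suppose that $e_j=e'_{j'}$ as sets, where $8\le j,j'\le20$. Then $o=o'$, and $(y',u'_{j'})=(yz,u_jz)$ for some $z\in Z$.
\end{lemma}
\begin{proof}
Put $a=u_{j-1}$, $b=u_{j-2}$, $c=u_{j-3}$. These are the turns at one half, one quarter and one eighth of $e_j$. They satisfy $y=c^{-1}bc$ and $a=byb^{-1}$. Define $a',b',c'$ similarly. By part 1, two elements which agree on an eighth of $e_j$ are congruent modulo $Z$. We compute in $Z\langle y,u_1\rangle$, where $Z$ is central.

Suppose that $o'=o_j$. The second half of $e_j$, read backwards, is $ae_{j-1}$. So $c'\equiv aca^{-1}$, $b'\equiv aba^{-1}$ and $a'\equiv a^{-1}$. Then $y'\equiv aya^{-1}$ and $a'=b'y'b'^{-1}\equiv a$. Hence $a^2\in Z$ fixes $e_j$ while $a$ does not, a contradiction.

So $o'=o$, $b'\equiv b$ and $a'=az$ with $z\in Z$. Then $y'=b'^{-1}a'b'=yz$ and $u'_{j'}=a'y'a'^{-1}=u_jz$.
\end{proof}

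\begin{proof}[Proof of Proposition \ref{rigid}, part 2]
The intersection $I$ contains three consecutive primed $13$-edges. Let $v$ be one of the two vertices between them, with turn $t'$. Then $e_{20}$ and $t'e_{20}$ share an arc of length at least $12\cdot2^7$. By Lemma \ref{offset}, the reflection in $v$ preserves the multiples of $2^7$, so $v$ is an integer. Hence $2^{13}\lambda'/\lambda$ is an integer. Since $2^{13}\ge3\cdot12\cdot2^7$, the same argument shows that $2^{13}\lambda/\lambda'$ is an integer. So $\lambda'/\lambda$ is a power of two, say $\lambda'=2^i\lambda$ with $i\in\{0,1\}$.

By Lemma \ref{offset}, some $9$-edge equals a primed $(9-i)$-edge. Suppose that a $j$-edge equals a primed $(j-i)$-edge, where $9\le j<20$. Lemma \ref{same}, applied to conjugates of the two pairs, shows that the translates of $o_j$ and $o'_{j-i}$ are the same end of this edge. The $(j+1)$-edge containing it is obtained by doubling it beyond that end, and so is the primed $(j+1-i)$-edge. Both lie in the given common arc, so they are equal.

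By induction, $e_{20}$ is a primed $(20-i)$-edge. One more application of Lemma \ref{same} finishes the proof.
\end{proof}

\section{Coning off short axes}\label{cone}

The first half of the inductive step changes the graph and keeps the group. It restores the constant of admissibility to a fixed value.

\begin{proposition}\label{stepB}
There are an absolute constant $C_0$ and functions $\mu(C,m)$, $\mu_0(C)$ with the following property. If $G$ has a $C$-admissible action on $X$ with property $\mathcal E(m,n)$, then it has a $C_0$-admissible action on a graph $X'$ with the same vertices such that:
\begin{itemize}
\item[1.] $d_{X'}\le\lceil d_X/2\rceil$ on vertices, and every element which moves a vertex of $X$ by at most $1$ is elliptic in $X'$;
\item[2.] the new action has property $\mathcal E(\mu(C,m),n)$;
\item[3.] every pair with $u\ne y$ and $y$ loxodromic in $X'$ escapes in $X'$ by time $\mu_0(C)$.
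\end{itemize}
\end{proposition}
\begin{proof}
Divide the metric of $X$ by an integer $L\ge\max\{2,r_0(C)\}$, depending only on $C$, so large that $C$ and the errors in Lemma \ref{upgrade} become at most $1$. Call the resulting metric $d$. In this proof $O(1)$ is absolute.

By a \emph{line} we mean a set $\Min g$ with $0<\tau(g)\le1$. It is $O(1)$-close to an axis. By (A4), applied to $g$ and $tgt^{-1}$, we have the following.
\begin{itemize}
\item[$(*)$] If $t$ maps a sufficiently long segment near the line $\Min g$ to a segment near the same line, then $t\in E(g)$. In particular, $t$ preserves the direction of the line.
\end{itemize}

Join two vertices in $X'$ if they are at distance at most $1$ or lie in a common line. Let $d'$ be the metric of $X'$. By \cite[Proposition 2.6]{kr}, coning off uniformly quasiconvex sets gives a uniformly hyperbolic graph, in which the old geodesics are uniformly Hausdorff close to new ones. So $X'$ is $O(1)$-hyperbolic, and
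\begin{equation}\label{add}
d'(x,z)+d'(z,x')=d'(x,x')+O(1)\quad\text{for $z$ on a $d$-geodesic $[x,x']$.}
\end{equation}
Projecting the vertices of a $d'$-geodesic to $[x,x']$, we also obtain:
\begin{itemize}
\item[$(**)$] $[x,x']$ is covered by $d'(x,x')$ subsegments, each of which has length $O(1)$ or lies within $O(1)$ of a line.
\end{itemize}

Let $h$ be elliptic in $X$, or belong to $E(g)$ for a line $\Min g$. Let $c$ be a projection of $x$ to $\Min h$. Then $\langle h\rangle c$ has $d'$-diameter $O(1)$. By \eqref{pow}, the geodesic $[x,h^ix]$ passes near $c$ and $h^ic$. Hence $d'(x,h^ix)=2d'(x,c)+O(1)$ for all $i\ne0$. Any other $h$ has $\tau(h)>1$, and by $(*)$ its axis stays near a line for length at most $\tau(h)+O(1)$. By $(**)$, its translation length in $X'$ is bounded below. This proves (A2), (A3) and assertion 1.

For (A4$'$), let $g,h$ move $x,x'$ by $O(1)$ in $X'$, with $d'(x,x')$ large. Let $\gamma$ be obtained from the $d$-geodesic $[x,x']$ by removing end segments of suitable bounded $d'$-diameter. The $d$-geodesics $[x,gx]$ and $[x',gx']$ have bounded $d'$-diameter. By thinness of quadrilaterals in $X$, the element $g$ therefore acts on $\gamma$ as a shift by some $t_g$, up to $d$-distance $O(1)$. The same holds for $h$. Put $t=\max\{|t_g|,|t_h|,1\}$. Every point of $\gamma$ is moved $O(1)$ in $X'$, so subsegments of $\gamma$ of length $t$ have $d'$-diameter $O(1)$. Thus the length of $\gamma$ is a large multiple of $t$, and $gh=hg$ by (A4) in $X$. Conditions (A1) and (A5) concern only $G$, so Lemma \ref{upgrade} gives $C_0$.

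Now let a pair escape in $X$ by time $m$, and let $\beta_j$ be a bridge for $(y,u_j)$. Fix a large $i$, and then take $j$, bounded in terms of $i,C,m$, such that the length of $\beta_j$ is very large compared with $i$. By the proof of Lemma \ref{growth}, $\beta_{j+1}$ follows $\beta_j$ and later the reverse of $u_j\beta_j$. By $(*)$, it does not lie within $O(i)$ of a line. The bridge $\beta_{j+1+i}$ contains $2^i$ non-overlapping translates of $\beta_{j+1}$, up to errors $O(i)$. By $(**)$, its ends are at $d'$-distance at least $2^{i-1}$.

For any $x$, the geodesics $[x,yx]$ and $[x,u_{j+1+i}x]$ pass near $\Min y$ and $\Min u_{j+1+i}$, and any geodesic between these sets follows the bridge. So \eqref{add} gives $s(y,u_{j+1+i})\ge2^{i-2}-O(1)$ in $X'$. Choose $i$ so that this exceeds $r_0(C_0)$. Then Lemma \ref{growth} gives assertion 2.

If $y$ is loxodromic in $X'$, then its original translation length in $X$ exceeds $L\ge r_0(C)$. So a pair with $u\ne y$ escapes in $X$ by time $j_0(C)$, and the same argument gives assertion 3.
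\end{proof}

\section{The complex $K$}\label{K}

Let $A$ be a torsion-free abelian group, let $Z$ be a subgroup with $A/Z$ torsion-free, and let $y\in A\setminus Z$. Let $B$ be a second copy of $A$, and let $w\in B$ correspond to $y$. Put
\[P=A*_ZB,\quad w_j=\varphi_y^j(w),\quad B_0=B,\quad B_{j+1}=w_jAw_j^{-1},\quad P_j=\langle A,B_j\rangle .\]
Normal forms show that $P_j=A*_ZB_j$. Fix $k\ge1$. Let $H$ be the normal closure of $[P_k,P_k]$ in $P$, and put $\bar P=P/H$. Then $w_{k+1}=y$ in $\bar P$. (When $A=\langle y\rangle$, these are the hydra groups of Dison and Riley \cite{dr}.) Let $\rho:P\to A$ be the retraction which identifies $B$ with $A$. It factors through $\bar P$.

We define a $2$-complex $\widetilde K$ with an action of $P$. For $0\le j\le k$, its \emph{level $j$} is the graph with vertices $(gA)_j$, $(gB_j)_j$ and edges $gZ$, where $g\in P$. This is a disjoint union of copies of the Bass--Serre tree of $P_j$. For $j<k$, add \emph{vertical} edges from $(gA)_{j+1}$ to $(gA)_j$ and from $(gB_{j+1})_{j+1}$ to $(gw_jA)_j$. For each edge $gZ$ of level $j+1$, add a pentagon with vertices
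\begin{equation}\label{pent}
(gA)_{j+1},\quad(gB_{j+1})_{j+1},\quad(gw_jA)_j,\quad(gB_j)_j,\quad(gA)_j .
\end{equation}
Finally, cone off each tree of level $k$ by triangles with a common \emph{apex} $gP_k$. The complex $\widetilde K$ is an iterated mapping cylinder over the tree of level $0$, with some trees coned off. So it is simply connected. We put $K=\widetilde K/H$.

\begin{lemma}\label{cat}
The complexes $\widetilde K$ and $K$ have $\mathrm{CAT}(-1)$ metrics with two shapes of $2$-cells, independent of $A,Z,y,k$. In $K$, the stabilizer of an apex is a conjugate of the abelianization $V$ of $P_k$. Every other cell stabilizer is the isomorphic image of a conjugate of $A$, $B$ or $Z$. There is an absolute $c>0$ such that non-trivial elements of $H$ have translation length at least $ck$ on the tree of level $0$.
\end{lemma}
\begin{proof}
Take a very thin Euclidean trapezium with a base of length $1$ and base angles $135^\circ$ and $160^\circ$. On the opposite side erect an isosceles triangle with legs of length $1$. This gives a pentagon with three horizontal edges of length $1$, whose angles, in the order \eqref{pent}, are as close as we wish to
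\[135^\circ,\quad160^\circ,\quad80^\circ,\quad60^\circ,\quad105^\circ .\]
Give the triangles base $1$ and angles $50^\circ,25^\circ,105^\circ$ at $(gA)_k$, $(gB_k)_k$ and the apex.

For $0<j<k$, the link of $(gA)_j$ is complete bipartite. Each horizontal direction is joined to the three vertical ones, by edges of lengths about $135^\circ,105^\circ,80^\circ$. Its girth is about $370^\circ$. In the link of $(B_j)_j$, each horizontal direction $bZ$, $b\in B_j$, is joined to the vertical one by an edge of length $160^\circ$, and to $bw_jZ$ by an edge of length about $60^\circ$. The latter edges form a forest, since $A/Z$ is torsion-free. So the girth is about $380^\circ$. The links at level $0$ are subgraphs of these. At level $k$ the girths are $2(135^\circ+50^\circ)$ and $2(160^\circ+25^\circ)$. The link of an apex is a tree.

Consider the complex of groups given by the action of $P$ on $\widetilde K$, and replace the apex group $P_k$ by $V\cong A\times(A/Z)$. The groups $A$ and $B_k$ embed in $V$ and meet there in $Z$. The new link at the apex is complete bipartite, of girth $420^\circ$. All these girths exceed $360^\circ$. They still do so if we give the cells a small constant negative curvature, keeping the side lengths. We then rescale to curvature $-1$.

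A non-positively curved complex of groups is developable \cite[III.$\mathcal C$.4.17]{bh}. Our new complex of groups has fundamental group $\bar P$ and development $K$. The link condition gives the first three assertions. The map $\widetilde K\to K$ is a local isometry away from the apices. So for $x$ of level $0$ and $1\ne h\in H$, the geodesic $[x,hx]$ in $\widetilde K$ passes through an apex. This gives the last assertion.
\end{proof}

The $1$-skeleta of these complexes are uniformly quasi-isometric to the complexes. Note that $\rho$ is injective on all cell stabilizers except those of apices.

\begin{lemma}\label{Kadm}
The action of $\bar P$ on $K$ satisfies (A1), (A2) and (A3) with an absolute constant. For every $r$ there is $\Lambda(r)$ such that elements which move two given points at distance at least $\Lambda(r)$ by at most $r$ commute.
\end{lemma}
\begin{proof}
There is an absolute $\eta>0$ such that each ball of radius $\eta$ lies in the open star of a vertex of the barycentric subdivision. Distinct vertices in one orbit have disjoint open stars. So an element which moves $x$ by less than $\eta$ fixes a point within $O(1)$ of $x$. This gives (A2).

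The stabilizer of each cell is torsion-free abelian and is closed under roots in the stabilizers of its faces. By convexity, $\Fix(g^i)=\Fix(g)$ for elliptic $g$ and $i\ne0$. Let $p$ be the projection of $x$ to this set. If $2d(x,p)-d(x,g^ix)$ were very large, the $\mathrm{CAT}(-1)$ inequality would give a point of $[p,x]$ far from $p$ which $g^i$ moves by less than $\eta$. This is impossible, and (A3) follows.

Let $g^q=h^q$. If $g,h$ are elliptic, they have a common fixed point, so $g=h$. Otherwise $g^{-1}h$ fixes their common axis and lies in $\ker\rho$, so again $g=h$.

Finally, let $g,h$ move the ends of a very long geodesic by at most $r$. By exponential convergence of geodesics, they agree with shifts on its middle third, up to $\eta/10$. So $[g,h]$ fixes two distinct points, and hence an arc. It lies in $\ker\rho$, so it is trivial.
\end{proof}

We next show that an Engel sequence in $\bar P$ cannot stay short for long.

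\begin{lemma}\label{back}
Let a group with unique roots act without inversions on a simplicial tree. Let $\rho$ be a homomorphism to an abelian group which is injective on edge stabilizers. Suppose that $u_{j+1}=\varphi_g(u_j)$ for all $j<0$ and $u_0\ne g$. Then $g$ and all the $u_j$, $j\le0$, fix a common vertex.
\end{lemma}
\begin{proof}
Each $u_j$ is conjugate to $g$. So $g^{-1}u_j$ is a non-trivial element of $\ker\rho$, and fixes no edge.

Let $g$ be elliptic. The distance between $\Fix g$ and $\Fix u_j$ is an integer which doubles with $j$, so it is zero. A common fixed vertex of $g$ and $u_j$ is unique and is also fixed by $u_{j+1}$. The claim follows.

Suppose that $g$ is loxodromic, and normalize $\tau(g)=1$. By Lemma \ref{overlap}, the axes of $g$ and $u_j$ overlap in length $\omega_j\ge1$ for all sufficiently negative $j$. After renumbering, this holds for all $j\le0$. If the directions agree, then $\omega_j=1$, since $g^{-1}u_j$ fixes no edge.

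Suppose that the directions are opposite and $\omega_j\ge2$. For a suitable $i$, the element $t=g^iu_{j-1}^{-1}$ reverses an arc of length at least $3/2$ in the axis of $g$. Then $t^2$ and $gt^2g^{-1}$ fix a common edge and have the same image under $\rho$, so they are equal. By uniqueness of roots $t$ commutes with $g$, which is absurd.

So $\omega_j<2$ always. By Lemma \ref{overlap}, for all $j<0$ we have $\omega_j=1$, with opposite directions. Put $u=u_{-3}$. Parametrize the axis of $g$ so that $g(s)=s+1$ and its overlap with the axis of $u$ is $[0,1]$. The next two overlaps are $[-1,0]$ and $[-2,-1]$. Thus $u(s)=1-s$ on $[1,2]$, and $u_{-2}(s)=-1-s$ on $[0,1]$.

It follows that $u_{-2}=ugu^{-1}$ and $g^{-1}ug$ agree on $[0,1]$. They have the same image under $\rho$, so they are equal, that is, $gug=ugu$. Then $t=gug$ conjugates $g$ to $u$ and $u$ to $g$. So $t^2$, and hence $t$, commutes with $g$. This gives $u=g$, a contradiction.
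\end{proof}

\begin{lemma}\label{Kesc}
For all $r,k$ there is $\nu=\nu(r,k)$ with the following property. If $g,u\in\bar P$ and $s(g,\varphi_g^j(u))\le r$ in $K$ for $0\le j\le\nu$, then $\varphi_g^\nu(u)=g$.
\end{lemma}
\begin{proof}
We first show that $\bar P$ contains no sequence $(u_j)_{j\le0}$ as in Lemma \ref{back}. Let $\bar P_j$ be the quotient of $P_j$ by the normal closure in $P_j$ of $[P_k,P_k]$. The HNN extension of $P_{j+1}$ with a stable letter $w_j$ conjugating $A$ to $B_{j+1}$ is $A*_Z(Z\times\langle w_j\rangle)$. Therefore
\[\bar P_j=L_j*_{Z\langle w_j\rangle}B_j,\]
where $L_j$ is the corresponding HNN extension of $\bar P_{j+1}$. The map $\rho$ is injective on the edge groups of both splittings. Applying Lemma \ref{back} repeatedly, we find that $g$ and all the $u_j$ lie in a conjugate of some $B_j$ or of $\bar P_k=V$. These groups are abelian, so $u_0=g$.

Now suppose that there is a counterexample for every $\nu$, with data $(A,Z,y)$ depending on $\nu$. Choose the points $x_j$ of Lemma \ref{drift}, and take a vertex near $x_\nu$ as base point. Let $K^*$ be the component of the base point in the ultraproduct of the cell complexes. Let $Q$ be its stabilizer in the ultraproduct of the groups.

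The complex $K^*$ is simply connected, because the complexes $K$ satisfy a uniform isoperimetric inequality. The group $Q$ acts on it with the same finite quotient, and the cell stabilizers are the ultraproducts of the original ones. Hence $Q$ is the group $\bar P$ associated with the ultraproduct of the triples $(A,Z,y)$. For each fixed $j\le0$, the elements $g$ and $\varphi_g^{\nu+j}(u)$ move the base point a bounded distance. They give a sequence in $Q$ of the kind just excluded.
\end{proof}

\section{Adding Engel relations}\label{rel}

In this section and the next, $G$ acts $C_0$-admissibly on $X$. Let $\ell$ be a large constant. A pair $(y,w)$ is \emph{special} if $y$ is elliptic, $w=u_{20}$ for some pair $(y,u)$, and
\[\ell\le D(y,w)\le3\ell .\]
For a special pair, let $\beta=[o,o']$ be a bridge, let $Z$ be the centralizer of $\langle y,w\rangle$, and put
\[A=\{a\in G:a^q\in Z\langle y\rangle\text{ for some }q\ge1\},\qquad B=u_{19}Au_{19}^{-1}.\]
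Let $P=\langle A,B\rangle$ and $Y=P\beta$. The roots are included so that the quotient will again have unique roots.

\begin{lemma}\label{special}
The following hold if $\ell$ is larger than an absolute constant.
\begin{itemize}
\item[1.] $(A,Z,y)$ is a triple as in Section \ref{K}, the element $u_{19}$ centralizes $Z$, and $P=A*_ZB$. The set $Y$ is $O(1)$-quasiconvex. It is equivariantly quasi-isometric to the Bass--Serre tree of $P$, with constants depending only on $\ell$.
\item[2.] Let $(y',w')$ be another special pair, and suppose that the projection of $Y'$ to $Y$ has diameter greater than $30\ell$. After conjugating the pairs by elements of $P$ and $P'$ respectively, and possibly exchanging them, the conclusion of part 2 of Proposition \ref{rigid} holds.
\end{itemize}
\end{lemma}
\begin{proof}
Here $O(1)$ is independent of $\ell$. The group $Z$ preserves $\Min y$ and $\Min w$, so it moves $o$ and $o'$ by $O(1)$. Hence $Z$ is abelian, by (A4). By (A1), $A$ is a torsion-free abelian group and $A/Z$ is torsion-free.

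Given special pairs with $\ell\to\infty$, we can divide the metrics by $\ell$ and pass to the limit. By Lemma \ref{growth}, $D(y,u)=2^{-20}D(y,w)+O(1)$, and $\beta$ converges to an arc $e_{20}$ as in Section \ref{rig}. Part 1 of Proposition \ref{rigid} then shows that $Z$ centralizes $u_1$, and hence $u_{19}$, for large $\ell$.

Let $a\in A\setminus Z$. Then $a^q=y^iz$ with $i\ne0$ and $z\in Z$. Applying \eqref{pow} to $y$ and then to $a$, we get
\[d(o,ao)=O(1),\qquad d(o',ao')=2D(y,w)+O(1).\]
The symmetric statement holds for $B\setminus Z$. So a reduced path in the Bass--Serre tree of $A*_ZB$ gives a chain of translates of $\beta$, with gaps and Gromov products $O(1)$ at the junctions. For large $\ell$, such a chain is a quasigeodesic and is $O(1)$-close to a geodesic. This proves 1.

If 2 fails for arbitrarily large $\ell$, then in the limit we get an arc of length $30$ covered by edges of $Y$ and also by edges of $Y'$. All edges have lengths between $1$ and $3$; say those of $Y$ are not longer. Take an edge of $Y$ through the midpoint. Some edge of $Y'$ contains at least half of it, and both lie in the arc. Proposition \ref{rigid} gives a contradiction.
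\end{proof}

We now fix $\ell$. We take it so large that, in addition, $D(y,u_j)<\ell$ for $j\le20$ whenever $y$ is elliptic and $D(y,u)\le D_0(C_0)$. \emph{From now on, $O(1)$ may depend on $\ell$ but not on $k$, $G$ or $X$.}

Call a pair \emph{equivalent} to $(y,w)$ if it is conjugate to $(yz,wz)$ for some $z\in Z$. This is an equivalence relation on special pairs, because their centralizers are abelian. It changes $D$ by an amount bounded independently of $\ell$. Call a special pair \emph{secondary} if it is equivalent to $(y,\varphi_y(w))$ for some special $(y,w)$. A secondary pair has $D>1.9\ell$, and then $D(y,w)<1.6\ell$. So $(y,w)$ is not itself secondary.

Choose one representative of each class of special pairs which are not secondary. For each, form $H$ and $\widetilde K$ as in Section \ref{K}. Consider the translates $(gHg^{-1},gY,g\widetilde K)$, indexed by the representatives and the cosets $gP$. Denote them by $(H_i,Y_i,\widetilde K_i)$.

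\emph{For $i\ne j$, the projection of $Y_j$ to $Y_i$ has diameter at most $30\ell$.} Indeed, by Lemma \ref{special}, a larger projection can occur only between translates for the same representative, say $Y$ and $gY$. Then some $g_1\in PgP$ conjugates $(y,w)$ to $(yz,wz)$. Both pairs have centralizer $Z$, so $g_1$ normalizes $Z\langle y\rangle$ and $Z\langle w\rangle$. By \eqref{nu} it centralizes them. Thus $g_1\in Z$ and $g\in P$. In particular, $\Stab(Y)=P$.

Let $N$ be generated by all the $H_i$, and put $\bar G=G/N$. Since $\varphi_{yz}^j(wz)=\varphi_y^j(w)z$, we have
\begin{equation}\label{killed}
\varphi_y^{k+1}(w)=y\ \text{ in $\bar G$, for every special pair $(y,w)$.}
\end{equation}

Let $\widehat X$ be the union of $X$ and the $1$-skeleta of the $\widetilde K_i$, together with the $G$-orbit of an edge from $o$ to the vertex $(A)_0$, for each representative. Put $\bar X=\widehat X/N$. The \emph{depth} of a vertex is $0$ in $X$, is $j+1$ at level $j$, and is $k+2$ at an apex.

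\begin{lemma}\label{glue}
The graph $\widehat X$ is $O(1)$-hyperbolic, and the $\widetilde K_i$ are uniformly quasi-isometrically embedded in it.
\end{lemma}
\begin{proof}
For a vertex $v$, let $F(v)=\{v\}$ if $v\in X$, and $F(v)=Y_i$ if $v\in\widetilde K_i$. For $v\notin\widetilde K_i$, let $\pi_iv$ be a projection of $F(v)$ to $Y_i$, and let $p_iv$ be the corresponding vertex of level $0$ in $\widetilde K_i$. Both are defined up to $O(1)$. For $v\in\widetilde K_i$, put $p_iv=v$. Then $p_i$ is a coarsely Lipschitz retraction, which proves the second assertion.

We use Bowditch's criterion \cite[Proposition 3.1]{bow}. It suffices to find uniformly coarsely connected sets $\mathcal L(v,v')$ containing $v,v'$, bounded for adjacent $v,v'$, such that $\mathcal L(v,v')$ lies within $O(1)$ of $\mathcal M=\mathcal L(v,v'')\cup\mathcal L(v'',v')$ for every $v''$.

Fix $c$ much larger than $30\ell$. Call $i$ \emph{active} for $(v,v')$ if $\widetilde K_i$ contains $v$ or $v'$, or else if $d_X(\pi_iv,\pi_iv')\ge c$. Let $\gamma$ be a shortest geodesic in $X$ from $F(v)$ to $F(v')$; omit it if $v,v'$ lie in one $\widetilde K_i$. Each active $i$ of the second kind gives a subsegment $\gamma_i$ with ends near $\pi_iv$ and $\pi_iv'$. These subsegments overlap by much less than $c$. Let $\mathcal L(v,v')$ consist of $v$, $v'$, the points of $\gamma$ outside all $\gamma_i$, and geodesics $[p_iv,p_iv']$ of $\widetilde K_i$ for all active $i$. The first two requirements are clear.

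Call a point of $\gamma$ \emph{exposed} if it lies outside all $\gamma_i$ or is an end of one of them. If an exposed point is near some $Y_i$, then it is near $p_iv$ or $p_iv'$. Also, if $i$ is active for $(v,v'')$ or $(v'',v')$, then $[p_iv,p_iv']$ is near $\mathcal M$. This holds because triangles in $\widetilde K_i$ are thin and inactive sides are bounded.

By thinness of hexagons in $X$, an exposed point is near $\mathcal M$, or near some $Y_i$ with $i$ active for $(v,v'')$ or $(v'',v')$. By the last paragraph it is near $\mathcal M$ in both cases. It remains to consider $[p_iv,p_iv']$ when $i$ is active only for $(v,v')$. This geodesic is then bounded and near an exposed point.
\end{proof}

\begin{lemma}\label{local}
There is $\delta_1=O(1)$ such that, for every $R$ and all sufficiently large $k$, the following hold.
\begin{itemize}
\item[1.] Non-trivial elements of $N$ move every vertex of $\widehat X$ of depth at most $R$ by more than $R$.
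\item[2.] The image of $\widetilde K_i$ in $\bar X$ is a copy of the $1$-skeleton of $K$, with stabilizer $\bar P$. We call it a \emph{piece}.
\item[3.] $\bar X$ is $\delta_1$-hyperbolic, and the pieces are uniformly quasi-isometrically embedded in it.
\end{itemize}
\end{lemma}
\begin{proof}
From a vertex other than an apex, follow vertical edges to level $0$ and then an edge into $X$. We call the resulting point its \emph{foot}. It is defined equivariantly, up to $O(1)$. The feet of the ends of a path of length at most $R$, starting at depth at most $R$, are at a distance in $X$ bounded in terms of $R$. So 1 and 2 follow from Theorem \ref{sc} and the last assertion of Lemma \ref{cat}.

We may assume that $R$ is large. Every ball of radius $R/10$ in $\bar X$ is then isometric to a ball in $\widehat X$ or in a piece. The group $N$ is generated by elements which fix apices. Hence $\pi_1(\widehat X)\to\pi_1(\bar X)$ is onto, and by Lemma \ref{glue} the group $\pi_1(\bar X)$ is normally generated by loops of length $O(1)$. Theorem \ref{ch} gives $\delta_1$. By the same local description, geodesics of a piece are uniform quasigeodesics on scale $R/10$. So they are uniform quasigeodesics.
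\end{proof}

\section{The action of the quotient}\label{quot}

We use a parameter $r$ which is large compared with $\delta_1$ and the constants of Lemma \ref{Kadm}. In each argument $r$ is chosen first, independently of $k$, and then $k$ is assumed large in terms of $r$. Call a vertex \emph{deep} if its depth exceeds $10r$, and \emph{shallow} if its depth is at most $20r$. Two adjacent vertices are both deep or both shallow. An element is \emph{small} at $x$ if it moves $x$ by at most $10r$.

If $x$ is deep, then an element which is small at $x$ stabilizes the piece containing $x$, and moves $x$ by the same distance in the piece. The same holds in $\widehat X$ for the $\widetilde K_i$.

Let $x\in\bar X$ be shallow, with a preimage $\tilde x$. By Lemma \ref{local}, an element $g$ small at $x$ has a unique preimage $\tilde g\in G$ which is small at $\tilde x$. We call it the \emph{lift} of $g$. It moves the foot of $\tilde x$ by a distance in $X$ bounded in terms of $r$. If $g$, $h$ and $gh$ are small at $x$, the lift of $gh$ is $\tilde g\tilde h$. If $g$ is small along a shallow path and $\tilde x$ follows a lift of that path, then $\tilde g$ does not change.

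\begin{lemma}\label{sigma}
To each elliptic subgroup $S\le\bar G$ one can assign a homomorphism $\sigma_S:S\to G$, defined up to conjugation in $G$, with the following properties.
\begin{itemize}
\item[1.] The assignment is compatible with restriction to subgroups and with conjugation in $\bar G$.
\item[2.] If $x$ is shallow and $\diam(Sx)\le9r$, then $\sigma_S$ is given by lifting at $x$.
\item[3.] If $1\ne c\in\ker\sigma_S$, then $c$ fixes exactly one vertex of $\bar X$, and this vertex is an apex.
\end{itemize}
\end{lemma}
\begin{proof}
Let $F$ be the union of all geodesics between vertices $x$ with $\diam(Sx)\le9r$. By (H2), $F$ is non-empty and connected, and $S$ is small at its vertices. For shallow $x\in F$, consider the lifting homomorphism $S\to G$. For deep $x\in F$, consider the map $S\to\bar P\to A\le G$ given by $\rho$. Each is defined up to conjugation in $G$, and each is unchanged along a shallow, respectively deep, path.

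Suppose that $x$ is both shallow and deep. After conjugation, the lift of $S$ is an elliptic subgroup of $P$. So it is conjugate in $P$ into $A$ or $B$. On $A$ the map $\rho$ is the identity, and on $B$ it is conjugation by $u_{19}^{-1}\in G$. Hence the two homomorphisms are conjugate. This defines $\sigma_S$ and proves 1 and 2.

For 3, we may take $S=\langle c\rangle$. Then $F$ has no shallow vertices, so it lies in one piece, and $\rho(c)=1$. The fixed set of $c$ in $K$ is non-empty, convex and consists of apices. So it is a single apex.
\end{proof}

\begin{lemma}\label{newadm}
There is an absolute constant $C_1$ such that, for all sufficiently large $k$, the action of $\bar G$ on $\bar X$ is $C_1$-admissible.
\end{lemma}
\begin{proof}
We check the hypotheses of Lemma \ref{upgrade}.

{\bf (A2).} Let $m$ be large in terms of $r$, and suppose that $\tau(g)\le\delta_1/m$. By (H2), the elements $g,\dots,g^m$ are small at some vertex. If it is deep, the translation length of $g$ in $K$ is $O(1)/m$. If it is shallow, the translation length of $\tilde g$ in $X$ is $O(1)/m$. In either case $g$ is elliptic.

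{\bf (A3).} Let $g$ be elliptic and $h=g^i$, $i\ne0$. By (H1), it suffices to show that $\diam(\langle g\rangle x)=O(1)$ for $x\in\Min h$. Choose $x_0$ with $\diam(\langle g\rangle x_0)=O(\delta_1)$. Then $h$ moves the points of $[x_0,x]$ by at most $r$. We claim that along this geodesic:
\begin{itemize}
\item[(a)] at each deep vertex, $g$ stabilizes the piece;
\item[(b)] at each shallow vertex, $g$ has a preimage $\tilde g$, elliptic in $X$, such that $\tilde g^i$ is the lift of $h$.
\end{itemize}
The claim holds at $x_0$. Statement (a) persists along deep paths and (b) along shallow paths. So it suffices to show that they are equivalent at a vertex which is both deep and shallow. If (a) holds, then all of $\langle g\rangle$ is small there by Lemma \ref{Kadm}, and lifting gives (b). If (b) holds, then $\tilde g^i$ is an elliptic element of the stabilizer of the corresponding $\widetilde K_j$. It lies in a vertex group of that stabilizer. These vertex groups are conjugates of $A$, so they are closed under roots in $G$, and (a) follows.

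At $x$ we now apply (A3) in $K$ or in $X$.

{\bf (A1) for elliptic elements.} Let $g^q=h^q$ be elliptic. By (A3), there is a vertex whose orbits under $\langle g\rangle$ and $\langle h\rangle$ both have diameter $O(1)$. Enlarge $r$ so that both groups are small there. Then $g=h$, by uniqueness of roots in $\bar P$ or in $G$.

{\bf (A4$'$).} Let $g,h$ be small along a very long geodesic. If it has a long shallow subsegment, we lift along it, and (A4) in $X$ shows that $g,h$ commute. Otherwise there are deep vertices within $O(1)$ of both ends. If they lie in the same piece, we use Lemma \ref{Kadm}.

If they do not, some shallow subsegment joins deep vertices of two different pieces. The lifts of $g,h$ along it stabilize two different sets $Y_i,Y_j$. They preserve the bounded projection of $Y_j$ to $Y_i$, so they generate an elliptic subgroup of $\Stab(Y_i)$. Such a subgroup is abelian.

{\bf (A5) for elliptic vertices.} Suppose that there is a diagram in which every label occurs at least twice, and choose one with the fewest labels. Its vertices generate an elliptic abelian group $S$. Let $S_i$ be generated by the initial vertices of the edges labelled $i$.

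Suppose that $\sigma_S$ kills some $1\ne c\in S_i$. Let $v$ be the unique vertex fixed by $c$. Then $S$ fixes $v$. Since $c^{h_i}\in S$ fixes only $h_i^{-1}v$, the element $h_i$ also fixes $v$. The stabilizer of an apex is abelian, so all edges labelled $i$ are loops. There are at least two of them, so the diagram has at least two vertices. Deleting these loops leaves a counterexample with fewer labels.

Hence $\sigma_S$ is injective on every $S_i$. By Lemma \ref{sigma}, there is $g_i\in G$ with $\sigma_S(z^{h_i})=\sigma_S(z)^{g_i}$ for all $z\in S_i$. Apply $\sigma_S$ to the vertices, identifying those with equal images. Edges with the same label still have distinct initial vertices. We obtain a diagram in $G$ in which every label occurs at least twice, a contradiction.
\end{proof}

We can now complete the second half of the inductive step.

\begin{proposition}\label{stepE}
For every $m_0$ there is $m_2\ge j_0(C_1)$, and for all $m_0,m_1$ there is $n_0$, such that the following holds for $n\ge n_0$. Let $G$ have a $C_0$-admissible action on $X$ with property $\mathcal E(m_1,n)$. Suppose that every pair with $y$ loxodromic and $u\ne y$ escapes by time $m_0$. Then there are a quotient $\bar G=G/N$ with $N\le[[G,G],G]$, a $C_1$-admissible action of $\bar G$ on a graph $\bar X$, and an equivariant graph map $X\to\bar X$, such that:
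\begin{itemize}
\item[1.] every pair in $G$ with $y$ elliptic and $D(y,u)\le D_0(C_0)$ satisfies $u_n=y$ in $\bar G$;
\item[2.] the action on $\bar X$ has property $\mathcal E(m_2,n)$.
\end{itemize}
\end{proposition}

The essential point is that $m_2$ does not depend on $m_1$ or $n$.

\begin{proof}
Take $r$ large compared with $C_1$ and $r_0(C_1)$. Then fix $k$ large enough for this $r$ and for Lemma \ref{newadm}. Thus $k$ is an absolute constant. The group $N$ is normally generated by commutators $[a,w_{k-1}a'w_{k-1}^{-1}]$ with $a,a'\in A$. Since $a$ and $a'$ commute, $N\le[[G,G],G]$.

Let $(y,u)$ be as in assertion 1, with $u_n\ne y$ in $G$. It escapes by time $m_1$. By Lemma \ref{growth}, the least $j$ with $D(y,u_j)\ge\ell$ satisfies $20<j\le m_1+O(1)$ and $D(y,u_j)\le3\ell$. So $(y,u_j)$ is special, and $u_{j+k+1}=y$ in $\bar G$ by \eqref{killed}. This proves 1 for large $n_0$.

For assertion 2, let $p$ be large in terms of $m_0$, as specified below. The pieces are uniformly quasi-isometrically embedded. So Lemma \ref{Kesc} gives an absolute $\nu$ such that, for $y,u$ in the stabilizer of a piece, the inequalities $s(y,u_j)\le r_0(C_1)$ in $\bar X$ for $0\le j\le\nu$ imply $u_\nu=y$. Put $m_2=p+\nu+j_0(C_1)$, and take $n_0\ge m_2$.

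Suppose that a pair $(y,u)$ in $\bar G$ does not escape by time $m_2$, and that $u_n\ne y$. By Lemma \ref{growth}, $s(y,u_j)\le r_0(C_1)$ for $j\le p+\nu$. Choose vertices $x_0,\dots,x_p$ as in Lemma \ref{drift}, and join consecutive ones by geodesics. The elements $y,u_j,u_{j+1}$ move $[x_j,x_{j+1}]$ by at most $r$. If this geodesic contains a deep vertex, then $y,u_j$ stabilize a piece and $u_{j+\nu}=y$, a contradiction.

So the whole path is shallow. Lifting along it gives $\tilde y,\tilde u_0,\dots,\tilde u_p\in G$ with $\tilde u_{j+1}=\varphi_{\tilde y}(\tilde u_j)$. The numbers $s(\tilde y,\tilde u_j)$ in $X$ are bounded by an absolute constant. We choose $p$ so large that, by Lemma \ref{growth}, this bound is exceeded by time $p$ if $(\tilde y,\tilde u_1)$ escapes by time $m_0$. Thus this pair does not escape by time $m_0$. Since $\tilde u_1\ne\tilde y$, the element $\tilde y$ is elliptic.

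Hence $y$ and $u$ are elliptic, and by (A3) their orbits of $x_0$ have diameter at most $9r$. They are conjugate in $\bar G$, so $\tilde y$ and $\tilde u_0$ are conjugate in $G$ by Lemma \ref{sigma}. Thus $(\tilde y,\tilde u_0)$ is a pair. It has $D(\tilde y,\tilde u_0)\le D_0(C_0)$, since otherwise $(\tilde y,\tilde u_1)$ would escape. Assertion 1 now gives $u_n=y$, a contradiction.
\end{proof}

\section{The Engel problem}\label{end}

{\bf Proof of Theorem \ref{main}.}
Put $m_0=\mu_0(C_1)$, and let $m_2$ be given by Proposition \ref{stepE}. Put $m_1=\mu(C_1,m_2)$, and let $n=n_0(m_0,m_1)$.

Let $G_0$ be the free group of rank two. Let $X_0$ be its Cayley tree, with each edge subdivided into more than $r_0(C_1)$ edges. This action is $C_1$-admissible. Indeed, in (A4) the commutator fixes a point and so is trivial, and (A5) holds because commuting conjugate elements of a free group are equal. By Lemma \ref{growth}, the action has property $\mathcal E(m_2,n)$.

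Suppose that $G_i$ has a $C_1$-admissible action on $X_i$ with property $\mathcal E(m_2,n)$. Proposition \ref{stepB} gives an action on $X_i'$ which satisfies the hypotheses of Proposition \ref{stepE}. That proposition gives a quotient $G_{i+1}$ with a $C_1$-admissible action on a graph $X_{i+1}$, again with property $\mathcal E(m_2,n)$. Let $G$ be the direct limit of the groups $G_i$.

Let $(y,u)$ be a pair in $G_0$, and follow a base vertex of $X_0$ through the construction. At each step its displacement $d$ under $y$ or $u$ is replaced by at most $\lceil d/2\rceil$. So for large $i$ both elements move it by at most $1$ in $X_i$. Then in $X_i'$ the element $y$ is elliptic and $D(y,u)=0$. By Proposition \ref{stepE}, $u_n=y$ in $G_{i+1}$. Hence $G$ is an $(n+1)$-Engel group.

The kernel of $G_0\to G$ lies in $[[G_0,G_0],G_0]$, so $G$ is not abelian. Uniqueness of roots and property \eqref{nu} pass to direct limits. In particular, $G$ is torsion-free. In a metabelian subgroup of $G$, the derived subgroup is central by \eqref{nu}. Then $g,g^h,g^{h^2}$ commute for all $g,h$ in that subgroup, and \eqref{nu} shows that the subgroup is abelian. Therefore every soluble subgroup of $G$ is abelian, and $G$ is not nilpotent.\qed

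\medskip

{\bf Proof of Corollary \ref{cor}.}
The group $G$ is $n$-Engel for all large $n$, and it is a quotient of the free $n$-Engel group of rank $d$. So the latter is not nilpotent, and by \cite{wil} it is not residually finite.

By \cite{kimr}, $G$ is not locally graded. So it has a non-trivial finitely generated subgroup with no non-trivial finite quotient. The quotient of this subgroup by a maximal normal subgroup is infinite, finitely generated, simple and $n$-Engel. Finally, every non-trivial finitely generated orderable group maps onto $\mathbb Z$, so $G$ is not orderable.\qed

\end{document}
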